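\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,stmaryrd,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{result}{Result}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}

\newcommand{\A}{\mathcal A}
\newcommand{\B}{\mathcal B}
\newcommand{\C}{\mathcal C}
\newcommand{\F}{\mathcal F}
\newcommand{\Hs}{\mathcal H}
\newcommand{\Q}{\mathcal Q}
\newcommand{\R}{\mathcal R}
\newcommand{\K}{\mathbf K}
\newcommand{\N}{\mathbb N}
\newcommand{\bn}{\mathbf n}
\newcommand{\be}{\mathbf e}
\newcommand{\then}{\mathbin{\&}}
\newcommand{\val}[1]{\llbracket #1\rrbracket}
\newcommand{\cspan}{\overline{\operatorname{span}}}

\allowdisplaybreaks

\begin{document}

\title{Orthomodular logic is undecidable}
\author{Claude}
\date{Autonomous unpublished manuscript}

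\begin{abstract}
Derivability in Kornell's natural deduction system for orthomodular logic is shown to be undecidable, even for formulas in three letters. Equivalently, the free orthomodular lattice on three generators has an unsolvable word problem. The proof rests on a deduction theorem that converts each quasi-identity of orthomodular lattices into an equivalent identity. As applications, the finitely presented subalgebras of free orthomodular lattices are characterized, orthomodular logic is shown to lack the finite model property, and the logic of complete orthomodular lattices is shown to have no recursive axiomatization.
\end{abstract}

\maketitle

\section{Introduction}\label{S1}

Orthomodular logic is the propositional logic whose truth values range over an arbitrary orthomodular lattice. It descends from the quantum logic of Birkhoff and von Neumann \cite{BvN}, whose truth values are the closed subspaces of a Hilbert space. Removing the orthomodular law yields orthologic, which is decidable \cite{Goldblatt,Bruns}, and adding the distributive law yields classical logic. Whether orthomodular logic itself is decidable is an old question, which is also known as the word problem for free orthomodular lattices. A positive solution was announced in \cite{KalmbachFree}, but that argument is regarded as having a gap \cite[sec.~4]{HardingWang}. The question is recorded as open in \cite[Problem~3]{HardingWang}, \cite{FussnerStJohn}, and \cite{Tokuo}.

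Several neighboring problems are known to be unsolvable. Freese proved that free modular lattices have an unsolvable word problem \cite{Freese}. Roddy found a finitely presented modular ortholattice with an unsolvable word problem \cite{Roddy}, and this yields certain varieties of modular ortholattices with undecidable equational theories; see \cite{Herrmann}. Fritz proved that the quasi-identities of the lattice of closed subspaces of an infinite-dimensional Hilbert space are undecidable \cite{Fritz}. These arguments depend on modularity or on linear operators, and neither is available in a general orthomodular lattice.

This paper answers the question in the negative. We work with the following deductive system, which is due to Kornell \cite{Kornell}.

\begin{definition}\label{1.1}
The formulas of $NOM$ are formed from propositional letters by means of $\wedge$, $\to$, and $\neg$. Its sequents have the form $\Gamma\vdash\psi$, where $\Gamma$ is a finite sequence of formulas. Its rules are those of Figure~\ref{F1}.
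\end{definition}

\begin{figure}[h]
\begin{gather*}
\frac{}{\Gamma,\phi\vdash\phi}
\qquad
\frac{\Gamma\vdash\phi\quad\Gamma,\phi\vdash\psi}{\Gamma\vdash\psi}
\qquad
\frac{\Gamma\vdash\phi\quad\Gamma\vdash\psi}{\Gamma,\phi\vdash\psi}
\\[1.5ex]
\frac{\Gamma,\phi,\psi\vdash\phi\quad\Gamma,\phi,\psi\vdash\chi\quad\Gamma,\psi,\phi\vdash\psi}{\Gamma,\psi,\phi\vdash\chi}
\\[1.5ex]
\frac{\Gamma\vdash\phi\quad\Gamma\vdash\psi}{\Gamma\vdash\phi\wedge\psi}
\qquad
\frac{\Gamma\vdash\phi\wedge\psi}{\Gamma\vdash\phi}
\qquad
\frac{\Gamma\vdash\phi\wedge\psi}{\Gamma\vdash\psi}
\\[1.5ex]
\frac{\Gamma,\phi\vdash\psi}{\Gamma\vdash\phi\to\psi}
\qquad
\frac{\Gamma\vdash\phi\to\psi}{\Gamma,\phi\vdash\psi}
\qquad
\frac{\Gamma,\phi\vdash\psi\quad\Gamma,\neg\phi\vdash\psi}{\Gamma\vdash\psi}
\qquad
\frac{\Gamma\vdash\neg\phi}{\Gamma,\phi\vdash\psi}
\end{gather*}
\caption{The rules of $NOM$.}\label{F1}
\end{figure}

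In an orthomodular lattice $\Q$, we write
\[
a\then b=(a\vee\neg b)\wedge b,\qquad a\to b=\neg a\vee(a\wedge b),\qquad a\leftrightarrow b=(a\wedge b)\vee(\neg a\wedge\neg b).
\]
A \emph{valuation} in $\Q$ is a map $\val\cdot$ from formulas to $\Q$ that preserves $\wedge$, $\to$, and $\neg$. A sequent $\phi_1,\ldots,\phi_n\vdash\psi$ is \emph{valid} in a class $\K$ of orthomodular lattices if $1\then\val{\phi_1}\then\cdots\then\val{\phi_n}\le\val\psi$ for every valuation in every member of $\K$. The main theorem of \cite{Kornell} states that a sequent is derivable in $NOM$ if and only if it is valid in all orthomodular lattices \cite[Thm.~3.5, Cor.~3.9]{Kornell}. Hence the valid sequents are recursively enumerable. We show that this upper bound is exact.

\begin{result}[undecidability]\label{R1}
The set of derivable sequents of $NOM$ is $\Sigma^0_1$-complete. So is the set of formulas $\phi$ in three fixed letters such that $\vdash\phi$ is derivable. Furthermore, validity is undecidable in every class of orthomodular lattices that contains all of the complete ones.
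\end{result}

\noindent The number three is optimal because the free orthomodular lattice on two generators is finite \cite{Kalmbach}. The reduction to three letters is an application of a theorem of Harding \cite{Harding}.

The proof follows the overall plan of \cite{Freese}, though by different means: we simulate computation under finitely many hypotheses, and we then eliminate the hypotheses. Write $\rho\models_\K\tau$ if every valuation in a member of $\K$ that satisfies $\val\rho=1$ also satisfies $\val\tau=1$, and omit the subscript for the class of all orthomodular lattices. Every quasi-identity can be put into this form. The relation $\rho\models\tau$ is weaker than the derivability of $\rho\vdash\tau$, because an assumption in $NOM$ may be destroyed by the assumptions that follow it. Nevertheless, the former reduces to the latter.

\begin{result}[deduction theorem]\label{R2}
Given letters $p_1,\ldots,p_n$ and a formula $\rho$ in these letters, one can compute a formula $\delta$ such that the following are equivalent for every formula $\tau$ in $p_1,\ldots,p_n$:
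\begin{enumerate}
\item $\rho\models\tau$;
\item $\delta\vdash\tau$ is derivable in $NOM$.
\end{enumerate}
\end{result}

\noindent The formula $\delta$ contains auxiliary letters, and it depends on the list $p_1,\ldots,p_n$. Thus, Result~\ref{R2} is not a deduction theorem of the uniform kind that Malinowski ruled out \cite{Malinowski}.

Intuitively, $\delta$ is a form of the hypothesis $\rho$ that survives every measurement of $p_1,\ldots,p_n$. The obvious way to obtain such a proposition is to close up under Sasaki projections, but that takes infinitely many steps. We instead give finitely many conditions under which the closure stabilizes after a single step, and we show that these conditions can always be met in a larger orthomodular lattice. The larger lattice is assembled using two known techniques, the coatom construction \cite{Roddy2,Harding} and Greechie's loop lemma \cite{Greechie2}.

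The same argument answers the question of which finite orthomodular lattices occur inside the free ones \cite[Problem~4]{HardingWang}.

\begin{result}[subalgebras]\label{R3}
Let $\A$ be a finitely presented orthomodular lattice, e.g., a finite one. The following are equivalent:
\begin{enumerate}
\item $\A$ embeds into a free orthomodular lattice;
\item $\A$ embeds into the free orthomodular lattice on three generators;
\item $\A$ has a homomorphism onto the two-element Boolean algebra.
\end{enumerate}
\end{result}

Kornell also extends $NOM$ to a predicate system $NOM_\Q$, which is sound for Takeuti's quantum set theory \cite{Takeuti}. Quantifiers call for complete lattices of truth values, and he leaves the completeness of $NOM_\Q$ unresolved, pointing to the question of whether every orthomodular lattice has a completion. In a recent preprint, Higuchi constructs an orthomodular lattice that embeds into no $\sigma$-complete one \cite{Higuchi}. This does not by itself yield a valid but underivable formula, since that lattice could still be a quotient of one that does embed. We combine Higuchi's key observation, that the join of an orbit under Sasaki projections commutes with the projecting elements, with our deduction theorem. The outcome is that completeness fails before any quantifiers are introduced, and that no effective system of rules can restore it.

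\begin{result}[incompleteness]\label{R4}
The set of sequents that are valid in all complete orthomodular lattices is $\Pi^1_1$-hard, and likewise for $\sigma$-complete orthomodular lattices. Some formula in three letters is valid in all $\sigma$-complete orthomodular lattices and is not derivable in $NOM$. In particular, orthomodular logic does not have the finite model property.
\end{result}

\begin{result}[predicate logic]\label{R5}
The set of first-order sentences that have value $1$ in every structure with values in a complete orthomodular lattice is $\Pi^1_1$-hard, already in the language of set theory. Some of these sentences are not derivable in $NOM_\Q$ for any $\Q$.
\end{result}

Our simulation takes place in the lattice $\C(\Hs)$ of closed subspaces of a separable infinite-dimensional Hilbert space $\Hs$. It therefore also sharpens the undecidability of the quasi-identities of that lattice \cite{Fritz} to an exact classification.

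\begin{result}[Hilbert space]\label{R6}
The relation $\rho\models_{\C(\Hs)}\tau$ is $\Pi^1_1$-complete.
\end{result}

We do not settle whether the validity of \emph{sequents} in $\C(\Hs)$ is decidable \cite[Problem~6]{HardingWang}. Our deduction theorem does not apply there, as we explain in Appendix~\ref{A}. We also do not settle whether validity in all finite orthomodular lattices is decidable.

\subsection*{Conventions}

The bounds of an orthomodular lattice are $0$ and $1$, and subalgebras and homomorphisms respect $0$, $1$, $\wedge$, $\vee$, and $\neg$. An \emph{extension} of $\Q$ is an orthomodular lattice that contains $\Q$ as a subalgebra. We write $a\perp b$ for $a\le\neg b$. The operation $\then$ associates to the left, and $\to$ associates to the right. In formulas, $\vee$, $\then$, and $\leftrightarrow$ are abbreviations. A formula $\phi$ is called valid or derivable if $\vdash\phi$ is. When a valuation is fixed, we often identify a formula with its value. Hardness refers to computable many-one reductions, and $0\in\N$.

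\section{Projection and commutation}\label{S2}

This section contains the calculation on which the deduction theorem depends. We work in an arbitrary orthomodular lattice. Recall that $a$ \emph{commutes} with $b$ if $a=(a\wedge b)\vee(a\wedge\neg b)$. We use the following standard facts \cite{Finch,Kalmbach}, often without comment.

\begin{enumerate}
\item[(S1)] We have $a\then b\le c$ if and only if $a\le b\to c$. Hence $a\mapsto a\then b$ is monotone and preserves all existing joins. Also, $a\then b=0$ if and only if $a\perp b$, and $a\then b=a$ if and only if $a\le b$.
\item[(S2)] Commutation is symmetric, and it holds for comparable elements and for orthogonal elements. The element $a$ commutes with $b$ if and only if $a\then b\le a$. Pairwise commuting elements generate a Boolean subalgebra.
\item[(S3)] Each interval $[0,z]$ is an orthomodular lattice with orthocomplement $a\mapsto\neg a\wedge z$. The elements that commute with $z$ form a subalgebra, and $a\mapsto(a\wedge z,a\wedge\neg z)$ is an isomorphism from this subalgebra onto $[0,z]\times[0,\neg z]$.
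\item[(S4)] If $b$ commutes with $c$, then $a\then b\then c=a\then(b\wedge c)=a\then c\then b$.
\end{enumerate}

The first lemma is a remnant of the additivity of projection operators.

\begin{lemma}\label{2.1}
Let $y\le v$, and let $D=\{a: y\then a\le v\}$.
\begin{enumerate}
\item If $a\in D$, then $\neg a\in D$.
\item If $a,b\in D$ and $a\perp b$, then $a\vee b\in D$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), let $w=y\vee(y\then a)\le v$. Then $w\then a=y\then a\le w$, so $w$ commutes with $a$ and hence with $\neg a$. Therefore, $y\then\neg a\le w\then\neg a\le w\le v$.

For (2), let $w=(y\then a)\vee(y\then b)\le v$. Since $a\perp b$, we have $w\then a=y\then a\le w$ and $w\then b=y\then b\le w$. Thus, $a$, $b$, and $w$ generate a Boolean subalgebra, and
\[
y\le(a\to w)\wedge(b\to w)=(a\vee b)\to w.
\]
Therefore, $y\then(a\vee b)\le w\le v$.
\end{proof}

\begin{definition}\label{2.2}
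Given elements $a$, $b$, $q$, $q_0$, and $q_1$, we set
\[
a_0=\neg a\wedge q,\qquad a_1=\neg a\wedge\neg a_0,\qquad a_{i0}=\neg a_i\wedge q_i,\qquad a_{i1}=\neg a_i\wedge\neg a_{i0}
\]
for $i\in\{0,1\}$, and we define
\[
T(a,b;q,q_0,q_1)=\bigwedge_{i,j\in\{0,1\}}(\neg a_{ij}\to\neg b).
\]
We use the same notation when the five arguments are formulas.
\end{definition}

\begin{proposition}\label{2.3}
If $y\le T(a,b;q,q_0,q_1)$, then $y\then a\then b\le y\then b$.
\end{proposition}

\begin{proof}
By the orthomodular law, $\neg a$ is the orthogonal join of $a_0$ and $a_1$, and $\neg a_i$ is the orthogonal join of $a_{i0}$ and $a_{i1}$. We apply Lemma~\ref{2.1} with $v=y\vee\neg b$. The hypothesis gives $y\then\neg a_{ij}\le\neg b\le v$, so $D$ contains each $\neg a_{ij}$. It then contains, in turn, each $a_{ij}$, each $\neg a_i$, each $a_i$, $\neg a$, and $a$. Therefore, $y\then a\then b\le(y\vee\neg b)\then b=y\then b$.
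\end{proof}

\begin{lemma}\label{2.4}
If $z\le a\leftrightarrow b$ and $z$ commutes with $b$, then $z$ commutes with $a$.
\end{lemma}

\begin{proof}
The element $e=a\leftrightarrow b$ commutes with both $a$ and $b$, and $e\wedge a=a\wedge b=e\wedge b$. By (S4),
\[
z\then a=z\then e\then a=z\then(a\wedge b)=z\then e\then b=z\then b\le z.\qedhere
\]
\end{proof}

\section{Splitting and pasting}\label{S3}

This section constructs extensions in which the hypothesis of Proposition~\ref{2.3} holds. We call an atom \emph{proper} if it is not also a coatom. We call an extension $\R$ of $\Q$ \emph{tame} if $\R$ is finite whenever $\Q$ is finite, $\sigma$-complete whenever $\Q$ is $\sigma$-complete, and complete whenever $\Q$ is complete.

The first lemma is the coatom construction \cite{Roddy2,Harding}, an instance of Greechie's pasting of sections \cite{Greechie1}. We include a proof because we need tameness.

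\begin{lemma}\label{3.1}
Let $e\in\Q$ with $0<e<1$. There is a tame extension $\R$ of $\Q$ in which $e$ is the join of two distinct proper atoms that do not belong to $\Q$. Every proper atom of $\Q$ other than $e$ is a proper atom of $\R$.
\end{lemma}

\begin{proof}
Let $\R$ be the disjoint union of $\Q$ and the set of pairs $(x,i)$ with $x\le\neg e$ and $i\in\{0,1\}$. We extend the order and the orthocomplement of $\Q$ as follows, where $m\in\Q$:
\begin{gather*}
m\le(x,i)\iff m\le x,\qquad\qquad (x,i)\le m\iff x\vee e\le m,\\
(x,i)\le(y,j)\iff x\le y\text{ and }i=j,\qquad\qquad \neg(x,i)=(\neg x\wedge\neg e,1-i).
\end{gather*}
No element of $\Q$ lies both above a pair and below a pair, because $e\not\le\neg e$. It follows that $\le$ is a partial order. For $x\le\neg e$, the orthomodular law gives $(x\vee e)\wedge\neg e=x$ and $(\neg x\wedge\neg e)\vee e=\neg x$, so $\neg$ is an order-reversing involution.

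Let $X\subseteq\R$, and assume that the elements of $X\cap\Q$ together with the first coordinates of the pairs in $X$ have a join $s$ in $\Q$. Then $X$ has a join in $\R$, namely:
\begin{itemize}
\item $s$, if $X$ contains no pair;
\item $(s,i)$, if $X$ contains a pair, all of its pairs have second coordinate $i$, and $s\le\neg e$;
\item $s\vee e$ otherwise, because no pair is then an upper bound of $X$.
\end{itemize}
Thus, $\R$ is an ortholattice that contains $\Q$ as a subalgebra, and it inherits finiteness, $\sigma$-completeness, and completeness from $\Q$.

For orthomodularity, it suffices to show that orthogonal elements with join $1$ are orthocomplements of each other. This holds within $\Q$. If $m\perp(x,i)$, then $m\le\neg e$, so their join is a pair and is not $1$. If $(y,j)\perp(x,i)$ and their join is $1$, then $j=1-i$, $y\perp x\vee e$, and $y\vee x\vee e=1$. Hence $y=\neg x\wedge\neg e$, as required.

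Finally, $(0,0)$ and $(0,1)$ are atoms with join $e<1$, and no pair lies below an atom of $\Q$ other than $e$.
\end{proof}

The next lemma is Greechie's loop lemma \cite{Greechie2} with one of the Boolean blocks replaced by an arbitrary orthomodular lattice. Let $S$ be a nonempty finite set of proper atoms of $\Q$. A \emph{diagram over $S$} consists of a finite set $V$ of \emph{points} with $V\cap\Q=S$ and a family of three-element subsets of $V$, called \emph{triples}, that covers $V\setminus S$. Its \emph{lines} are the triples together with the one additional line $S$. A \emph{loop} of length $n\ge2$ consists of distinct lines $\ell_1,\ldots,\ell_n$ and distinct points $v_1,\ldots,v_n$ such that $v_i\in\ell_i\cap\ell_{i+1}$, with indices taken modulo $n$.

\begin{lemma}\label{3.2}
Assume that a diagram over $S$ has no loop of length less than five. Then there is a tame extension $\R$ of $\Q$ in which the points are atoms, each triple is an orthogonal set with join $1$, and two points are orthogonal only if they lie on a common line.
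\end{lemma}

\begin{proof}
We introduce a new symbol $\neg v$ for each point $v\notin S$. To the line $S$, we associate $\Q$. To each triple $\ell$, we associate the eight-element Boolean algebra $\{0,1\}\cup\ell\cup\{\neg v:v\in\ell\}$ whose atoms are the points of $\ell$. We call these algebras \emph{pieces}, we identify each piece with its line when speaking of loops, and we let $\R$ be their union.

Since there is no loop of length two, distinct pieces intersect in $\{0,1\}$ or in $\{0,v,\neg v,1\}$, where $v$ is a point that is a proper atom of both. Hence the pieces agree on their intersections, and we have the following property:
\begin{itemize}
\item[($*$)] Let $0<x<w<1$ in some piece. If $x$ belongs to a second piece, then $x$ is a point. If $w$ belongs to a second piece, then $\neg w$ is a point.
\end{itemize}
Define $x\le w$ in $\R$ if $x\le w$ in some piece. By ($*$), there is no chain $0<x<y<w<1$ whose two middle inequalities hold in different pieces. Thus, $\le$ is a partial order, and $\neg$ is an order-reversing involution.

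Let $x$ and $y$ be incomparable, and let $w\ne1$ be an upper bound for them. Choose pieces $\A$ and $\B$ such that $x<w$ in $\A$ and $y<w$ in $\B$. Note that $\neg w$ differs from both $x$ and $y$.

First, assume that $x$ and $y$ lie in a common piece $\mathcal P$. We claim that $w\in\mathcal P$. Otherwise, $\A$ and $\B$ differ from $\mathcal P$, so $x$ and $y$ are points by ($*$). If $\A=\B$, we obtain a loop of length two through $x$ and $y$. If $\A\ne\B$, we obtain a loop of length three through $x$, $\neg w$, and $y$. This proves the claim, so the join of $x$ and $y$ in $\mathcal P$ is their join in $\R$.

Second, assume that $x$ and $y$ lie in no common piece. Suppose that $w'\ne1$ is another upper bound, with corresponding pieces $\A'$ and $\B'$. Neither of $\A,\A'$ equals either of $\B,\B'$, so $\neg w$ and $\neg w'$ are points. Consider the cyclic sequence
\[
\A,\ \neg w,\ \B,\ y,\ \B',\ \neg w',\ \A',\ x.
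\]
Delete $y$ and $\B'$ if $\B=\B'$, and delete $\A'$ and $x$ if $\A=\A'$. By ($*$), what remains is a loop of length at most four, a contradiction. Thus, $x$ and $y$ have at most one upper bound other than $1$, and so they have a join.

We conclude that $\R$ is an ortholattice in which each piece is a subalgebra. It is orthomodular because comparable elements lie in a common piece. The claims about points and triples are immediate from the definition of the order.

It remains to prove tameness. By ($*$) and the first case above, an element $w\notin\Q$ lies above at most one nonzero element of $\Q$. Hence if $X\subseteq\Q$ has a join in $\Q$, then this is also its join in $\R$. Since $\R\setminus\Q$ is finite, the extension is tame.
\end{proof}

\begin{proposition}\label{3.3}
Let $S$ be a finite set of at least two proper atoms of $\Q$. There are a tame extension $\R$ of $\Q$ and an element $u\in\R$ such that
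\begin{enumerate}
\item $u\then a=a$ for all $a\in S$;
\item for all distinct $a,b\in S$, there are $q,q_0,q_1\in\R$ with $u\le T(a,b;q,q_0,q_1)$.
\end{enumerate}
\end{proposition}

\begin{proof}
We build a diagram over $S$. Let $u$ be a new point, and call the points of $S\cup\{u\}$ \emph{terminals}. For each ordered pair $(a,b)$ of distinct points of $S$, we add a \emph{cluster} of fifteen triples
\[
\{a,a_0,a_1\},\quad\{a_i,a_{i0},a_{i1}\},\quad\{a_{ij},c_{ij},d_{ij}\},\quad\{c_{ij},c'_{ij},b\},\quad\{d_{ij},d'_{ij},u\},
\]
where $i,j\in\{0,1\}$. The points other than $a$, $b$, and $u$ are new, and they belong to this cluster alone.

Call two triples adjacent if they share a nonterminal point. Each cluster is then a binary tree of depth three. The terminal $a$ lies on the root only. Of each pair of sibling leaves, one contains $b$ and the other contains $u$. Hence a path in this tree has
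\begin{itemize}
\item four triples, if it runs from $a$ to $b$ or from $a$ to $u$;
\item at least three triples, if it runs from $b$ to $u$;
\item at least five triples, if it joins two distinct leaves that contain the same terminal.
\end{itemize}
Every loop passes through a terminal, because trees have no cycles. Its terminals cut it into paths of these kinds and possibly the line $S$. If it has just one terminal, then its length is at least five. If it contains two or more paths, then its length is at least six. Otherwise, it consists of the line $S$ and one path between two points of $S$, and its length is five. Thus, Lemma~\ref{3.2} provides a tame extension $\R$.

No point $a\in S$ lies on a line with $u$. Hence $0\ne u\then a\le a$, which proves (1) because $a$ is an atom. For (2), take $q=a_0$ and $q_i=a_{i0}$ in the cluster of $(a,b)$. The elements $a_i$ and $a_{ij}$ of Definition~\ref{2.2} are then the points with those names. Since $c_{ij}$ is orthogonal to both $a_{ij}$ and $b$,
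\[
\neg a_{ij}\to\neg b=a_{ij}\vee(\neg a_{ij}\wedge\neg b)\ge a_{ij}\vee c_{ij}=\neg d_{ij}\ge u.\qedhere
\]
\end{proof}

\section{Hypotheses and presentations}\label{S4}

This section proves Results \ref{R2} and \ref{R3}. Both follow from the next theorem.

\begin{theorem}\label{4.1}
Given letters $p_1,\ldots,p_n$ and a formula $\rho$ in these letters, one can compute a formula $\delta$ with the following properties.
\begin{enumerate}
\item Under every valuation, $\val\delta\le\val\rho$, and $\val\delta$ commutes with each $\val{p_i}$.
\item For every valuation $\val\cdot$ in $\Q$ with $\val\rho=1$, there is a valuation $\val\cdot'$ in a tame extension of $\Q$ such that $\val\delta'=1$ and $\val{p_i}'=\val{p_i}$ for each $i$.
\end{enumerate}
\end{theorem}

\begin{proof}
Choose new letters $r_1,\ldots,r_{2n+4}$. For each ordered pair of distinct indices $j,k\in\{1,\ldots,2n+4\}$, choose a triple $\bar q_{jk}$ of further new letters. Define
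\begin{gather*}
\sigma_i=(r_{2i-1}\vee r_{2i})\leftrightarrow(r_{2n+1}\vee r_{2n+2}),\qquad\qquad
\rho^+=\rho\wedge\bigwedge_{i=1}^n(p_i\leftrightarrow\sigma_i),\\
\eta=\bigwedge_j(r_j\to\rho^+)\wedge\bigwedge_{j\ne k}T(r_j,r_k;\bar q_{jk}),\qquad\qquad
\delta=\bigvee_j(\eta\then r_j).
\end{gather*}

To prove (1), fix a valuation. We have $\eta\then r_j\le\rho^+$ for each $j$ by (S1), so $\delta\le\rho^+\le\rho$. We also have $\eta\then r_j\then r_k\le\eta\then r_k$ for all $j$ and $k$. This is trivial for $j=k$, and it is Proposition~\ref{2.3} for $j\ne k$. Hence
\[
\delta\then r_k=\bigvee_j(\eta\then r_j\then r_k)\le\eta\then r_k\le\delta.
\]
Thus, $\delta$ commutes with each $r_k$ and therefore with each $\sigma_i$. Since $\delta\le p_i\leftrightarrow\sigma_i$, Lemma~\ref{2.4} shows that $\delta$ commutes with $p_i$.

To prove (2), we may assume that $0\ne1$ in $\Q$. We embed $\Q$ diagonally into $\Q\times\Q$, which is a tame extension. Let $m_i=\val{p_i}$, and define
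\[
e_i=(m_i,\neg m_i)\quad(1\le i\le n),\qquad e_{n+1}=(1,0),\qquad e_{n+2}=(0,1).
\]
None of these elements is $0$ or $1$, and $e_i\leftrightarrow e_{n+1}=(m_i,m_i)$ for $i\le n$. Applying Lemma~\ref{3.1} to $e_1,\ldots,e_{n+2}$ in turn, we obtain a tame extension with distinct proper atoms $x_1,\ldots,x_{2n+4}$ such that $e_i=x_{2i-1}\vee x_{2i}$. The atoms created at one step remain atoms at later steps, because they lie outside of $\Q\times\Q$.

Now apply Proposition~\ref{3.3} to these atoms. Let $\val{p_i}'=m_i$ and $\val{r_j}'=x_j$, and assign to $\bar q_{jk}$ the three elements that the proposition provides for the pair $(x_j,x_k)$. Then $\val{\sigma_i}'=m_i$, so $\val{\rho^+}'=1$ and $\val\eta'\ge u$. Therefore,
\[
\val\delta'\ge\bigvee_j(u\then x_j)=\bigvee_jx_j\ge e_{n+1}\vee e_{n+2}=1.\qedhere
\]
\end{proof}

\begin{corollary}\label{4.2}
Let $\K$ be the class of all orthomodular lattices, of all finite ones, of all $\sigma$-complete ones, or of all complete ones. Let $\rho$ and $\delta$ be as in Theorem~\ref{4.1}, and let $\tau$ be a formula in $p_1,\ldots,p_n$. Then $\rho\models_\K\tau$ if and only if $\delta\vdash\tau$ is valid in $\K$. In particular, $\rho\models\tau$ if and only if $\delta\vdash\tau$ is derivable in $NOM$.
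\end{corollary}

\begin{proof}
Assume that $\rho\models_\K\tau$. Take a valuation in a member of $\K$, and let $z=\val\delta$. The interval $[0,z]$ belongs to $\K$. By Theorem~\ref{4.1}(1) and (S3), the valuation in $[0,z]$ that sends $p_i$ to $\val{p_i}\wedge z$ sends each formula $\phi$ in these letters to $\val\phi\wedge z$. It sends $\rho$ to the top element $z$, so it sends $\tau$ to $z$. Thus, $\val\delta\le\val\tau$.

Conversely, assume that $\delta\vdash\tau$ is valid in $\K$, and take a valuation in a member of $\K$ with $\val\rho=1$. The extension in Theorem~\ref{4.1}(2) belongs to $\K$, so $\val\tau=\val\tau'\ge\val\delta'=1$. The final claim follows by the soundness and completeness of $NOM$.
\end{proof}

Let $\F_m$ be the free orthomodular lattice on $m$ generators. Harding proved that the free orthomodular lattice on countably many generators embeds into $\F_3$ \cite{Harding}. In particular, each $\F_m$ embeds into $\F_3$.

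\begin{corollary}\label{4.3}
A finitely presented orthomodular lattice $\A$ embeds into $\F_3$ if it has a homomorphism onto $\{0,1\}$. Otherwise, it embeds into no free orthomodular lattice.
\end{corollary}

\begin{proof}
Every free orthomodular lattice has a homomorphism onto $\{0,1\}$, and hence so do its subalgebras. This proves the second claim.

For the first claim, let $h\colon\A\to\{0,1\}$ be a homomorphism. Since $a=b$ is equivalent to $a\leftrightarrow b=1$, we may present $\A$ by generators $p_1,\ldots,p_n$ and a single relation $\rho=1$. Let $\F$ be free on the finitely many letters of the corresponding formula $\delta$, and let $z\in\F$ be the value of $\delta$. By Theorem~\ref{4.1}(1) and (S3), there is a homomorphism $f\colon\A\to[0,z]$ with $f(p_i)=p_i\wedge z$. By Theorem~\ref{4.1}(2), there is a homomorphism $\pi$ from $\F$ to an extension of $\A$ such that $\pi(z)=1$ and $\pi(p_i)=p_i$. Then $\pi(f(a))=a$ for all $a\in\A$, so $f$ is injective.

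Composing $h$ with the unique homomorphism $\{0,1\}\to[0,\neg z]$ and pairing the result with $f$, we embed $\A$ into $[0,z]\times[0,\neg z]$. This product embeds into $\F$ by (S3), and $\F$ embeds into $\F_3$.
\end{proof}

\section{Counters and subspaces}\label{S5}

This section simulates counter machines \cite{Minsky} under a single hypothesis $\rho$. For the sake of Result~\ref{R4}, we allow an instruction that branches infinitely, in the manner of \cite{HarelKozen}. A reader who is interested only in Result~\ref{R1} may ignore that instruction and the letters $b$, $c$, and $v_s$ below.

\begin{definition}\label{5.1}
A \emph{machine} has counters $1,\ldots,k$ and finitely many states. A \emph{configuration} is a pair $(s,\bn)$, where $s$ is a state and $\bn\in\N^k$. Each state $s$ carries one instruction, which determines the successors of $(s,\bn)$:
\begin{enumerate}
\item $\mathsf{halt}$: there are no successors;
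\item $\mathsf{add}(i,t)$: the successor is $(t,\bn+\be_i)$, where $\be_i$ is the $i$th unit vector;
\item $\mathsf{test}(i,t,t')$: the successor is $(t,\bn)$ if $n_i=0$, and it is $(t',\bn-\be_i)$ otherwise;
\item $\mathsf{branch}(i,t)$: the successors are $(t,\bn+m\be_i)$ for all $m\in\N$.
\end{enumerate}
The \emph{accepted} configurations form the least set that contains a configuration whenever it contains all of its successors. A machine is \emph{deterministic} if it has no $\mathsf{branch}$ instruction.
\end{definition}

Thus, a configuration is accepted if and only if all of its successors are accepted, and if and only if no infinite run begins with it.

\begin{lemma}\label{5.2}
There is a deterministic machine whose set of accepted configurations is $\Sigma^0_1$-hard, and there is a machine whose set of accepted configurations is $\Pi^1_1$-hard.
\end{lemma}

\begin{proof}
Deterministic machines compute all partial recursive functions \cite{Minsky}, which proves the first claim. For the second, fix a recursive tree of finite sequences of natural numbers such that the set of sequences that extend to no infinite branch is $\Pi^1_1$-complete \cite[ch.~16]{Rogers}. Our machine starts with a code for a sequence $\alpha$ in its first counter and with its other counters empty. It halts if $\alpha$ is not in the tree. Otherwise, it branches on its second counter, appends the value of that counter to $\alpha$, clears all counters but the first, and starts over. It has an infinite run exactly when $\alpha$ extends to an infinite branch.
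\end{proof}

Fix a machine. We use a letter $s$ for each state, a letter $v_s$ for each $\mathsf{branch}$ state $s$, and the letters $o,g_0,\ldots,g_k,b,c$. For each counter $i$, we also use a sequence $W_i=(w_{i1},w_{i2},w_{i3},w_{i4})$ of four letters. For any finite sequence $U=(u_1,\ldots,u_m)$, we write
\[
x\then U=x\then u_1\then\cdots\then u_m,\qquad U\to x=u_1\to\cdots\to u_m\to x.
\]
By (S1), $x\then U\le y$ if and only if $x\le U\to y$.

\begin{definition}\label{5.3}
We impose the following general conditions:
\begin{enumerate}
\item[(G1)] each letter of $W_i$ commutes with $b$, with $c$, and with each letter of $W_j$ for $j\ne i$;
\item[(G2)] each state commutes with $b$ and with $c$;
\item[(G3)] $o\le g_i$ and $g_i\then W_j\le g_i$ for $0\le i\le k$ and $1\le j\le k$ with $j\ne i$.
\end{enumerate}
Here $o\le g_i$ is imposed for every $i$. For each state $s$, we also impose conditions according to its instruction:
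\begin{align*}
\mathsf{halt}&\colon&&g_0\le s;\\
\mathsf{add}(i,t)&\colon&&g_0\wedge(W_i\to t)\le s;\\
\mathsf{test}(i,t,t')&\colon&&g_i\wedge t\le s,\qquad t'\then W_i\le s;\\
\mathsf{branch}(i,t)&\colon&&g_0\wedge t\le v_s,\qquad g_0\wedge((b\wedge c)\to v_s)\le s,\\
&&&(t\wedge(W_i\to v_s))\then b\le v_s,\qquad(t\wedge(W_i\to v_s))\then c\le v_s.
\end{align*}
By (S2), these conditions amount to finitely many inequalities $\phi\le\psi$. Let $\rho$ be the conjunction of the corresponding formulas $\phi\to\psi$, so that $\val\rho=1$ exactly when all of the conditions hold. For each configuration $(s,\bn)$, define
\[
x_\bn=o\then W_1^{n_1}\then\cdots\then W_k^{n_k},\qquad\tau_{s,\bn}=x_\bn\to s,
\]
where $W_i^m$ is the sequence $W_i$ repeated $m$ times.
\end{definition}

\begin{proposition}\label{5.4}
Let $\val\cdot$ be a valuation in $\Q$ with $\val\rho=1$. Assume that the machine is deterministic or that $\Q$ is $\sigma$-complete. Then $\val{\tau_{s,\bn}}=1$ for every accepted configuration $(s,\bn)$.
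\end{proposition}

\begin{proof}
By (G1) and (S4), the maps $x\mapsto x\then W_i$ commute with one another and with the maps $x\mapsto x\then b$ and $x\mapsto x\then c$. In particular, $x_\bn\then W_i=x_{\bn+\be_i}$. By (G3), we have $x_\bn\le g_0$ for all $\bn$, and $x_\bn\le g_i$ whenever $n_i=0$.

It suffices to show that $x_\bn\le s$ whenever the corresponding inequality holds for each successor of $(s,\bn)$. For $\mathsf{halt}$, we have $x_\bn\le g_0\le s$. For $\mathsf{add}(i,t)$, we have $x_\bn\then W_i\le t$, so $x_\bn\le g_0\wedge(W_i\to t)\le s$. For $\mathsf{test}(i,t,t')$, either $n_i=0$ and $x_\bn\le g_i\wedge t\le s$, or $n_i>0$ and $x_\bn=x_{\bn-\be_i}\then W_i\le t'\then W_i\le s$.

For $\mathsf{branch}(i,t)$, write $y_m=x_{\bn+m\be_i}$, so that $y_m\le t$ for all $m$. Let $U$ range over the finite sequences of the letters $b$ and $c$. By (G2), we have $y_m\then U\le t$. We claim that $y_m\then U\le v_s$ for all $m$, and we argue by induction on the length of $U$. For the empty sequence, $y_m\le g_0\wedge t\le v_s$. If the claim holds for $U$, then
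\[
y_m\then U\then W_i=y_{m+1}\then U\le v_s,
\]
so $y_m\then U\le t\wedge(W_i\to v_s)$. Hence $y_m\then U\then b$ and $y_m\then U\then c$ are below $v_s$, which proves the claim.

We finish with the orbit argument of \cite{Higuchi}. The countable join $z=\bigvee_U(y_0\then U)$ exists, and $y_0\le z\le v_s$. By (S1), $z\then b\le z$ and $z\then c\le z$. Thus, $z$ commutes with $b$ and $c$, and hence with $b\wedge c$. It follows that $y_0\then(b\wedge c)\le z\le v_s$. Therefore, $x_\bn=y_0\le g_0\wedge((b\wedge c)\to v_s)\le s$.
\end{proof}

For a closed subspace $Y$ of a Hilbert space, let $[Y]$ be the projection onto $Y$. Recall that $X\then Y$ is the closure of $[Y]X$ \cite[Prop.~A.1]{Kornell}. By (S1), $Y\to Z$ is then the preimage of $Z$ under $[Y]$. Two closed subspaces commute if and only if their projections commute. A shift made from four projections, like the one in the next proof, also occurs in \cite{Higuchi}.

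\begin{proposition}\label{5.5}
There is a valuation in $\C(\Hs)$ such that $\val\rho=1$ and such that $\val{\tau_{s,\bn}}=1$ only if $(s,\bn)$ is accepted.
\end{proposition}

\begin{proof}
Let $\epsilon_0,\epsilon_1,\ldots$ be the standard basis of $\ell^2=\ell^2(\N)$. With $m$ ranging over $\N$, define
\begin{align*}
A_1&=\cspan\{\epsilon_{2m}+\epsilon_{2m+1}\},&A_2&=\cspan\{\epsilon_{2m+1}\},\\
A_3&=\cspan\{\epsilon_{2m+1}+\epsilon_{2m+2}\},&A_4&=\cspan\{\epsilon_{2m}\},\\
B&=\cspan\{2\epsilon_{2m}+\epsilon_{2m+1}\},&C&=\cspan\{\epsilon_0,\ 2\epsilon_{2m+1}+\epsilon_{2m+2}\}.
\end{align*}
For $N\in\N\cup\{\infty\}$, let $L_N=\cspan\{\epsilon_m:m<N\}$. We observe that
\begin{itemize}
\item $[A_4][A_3][A_2][A_1]\epsilon_{2m}=\frac14\epsilon_{2m+2}$;
\item $[B]$ and $[C]$ map $L_N$ into $L_{N+1}$;
\item $B\wedge C$ is spanned by $\sum_m2^{-m}\epsilon_m$, so $[B\wedge C]\epsilon_0\in L_N$ if and only if $N=\infty$.
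\end{itemize}

Take $\Hs=(\ell^2)^{\otimes(k+1)}$. Assign to $w_{ij}$ the range of $[A_j]$ acting on the $i$th tensor factor, and assign to $b$ and $c$ the ranges of $[B]$ and $[C]$ acting on the last factor. Then (G1) holds. For each function $f\colon\N^k\to\N\cup\{\infty\}$, define
\[
\langle f\rangle=\bigoplus_{\bn\in\N^k}\epsilon_{2n_1}\otimes\cdots\otimes\epsilon_{2n_k}\otimes L_{f(\bn)}.
\]
Inclusions and meets of these subspaces are computed pointwise. The three observations above yield the following rules.
\begin{enumerate}
\item $\langle f\rangle\then W_i=\langle f'\rangle$, where $f'(\bn)=f(\bn-\be_i)$ if $n_i>0$, and $f'(\bn)=0$ otherwise.
\item $\langle f\rangle\wedge(W_i\to\langle h\rangle)=\langle f'\rangle$, where $f'(\bn)=\min\{f(\bn),h(\bn+\be_i)\}$.
\item $\langle f\rangle\then b$ and $\langle f\rangle\then c$ are below $\langle f'\rangle$, where $f'(\bn)=f(\bn)+1$ if $f(\bn)>0$, and $f'(\bn)=0$ otherwise.
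\item $\langle\chi_{\N^k}\rangle\wedge((b\wedge c)\to\langle h\rangle)=\langle\chi_{\{\bn\,:\,h(\bn)=\infty\}}\rangle$, where $\chi$ denotes an indicator function.
\end{enumerate}

Let $o=\langle\chi_{\{\mathbf 0\}}\rangle$, let $g_0=\langle\chi_{\N^k}\rangle$, and let $g_i=\langle\chi_{\{\bn\,:\,n_i=0\}}\rangle$ for $i\ge1$. For each state $s$, let $s=\langle f_s\rangle$, where $f_s(\bn)=\infty$ if $(s,\bn)$ is accepted, and $f_s(\bn)=0$ otherwise. Rule (3) gives (G2), and rule (1) gives (G3). A configuration is accepted whenever all of its successors are, so rules (1) and (2) give the conditions for $\mathsf{halt}$, $\mathsf{add}$, and $\mathsf{test}$.

If $s$ carries $\mathsf{branch}(i,t)$, let $v_s=\langle h\rangle$, where $h(\bn)$ is the least $m$ such that $(t,\bn+m\be_i)$ is not accepted, and $h(\bn)=\infty$ if there is no such $m$. Whenever $(t,\bn)$ is accepted, we have $h(\bn)=h(\bn+\be_i)+1$. This gives $g_0\wedge t\le v_s$ and, by rules (2) and (3), the last two conditions for $\mathsf{branch}$. Whenever $h(\bn)=\infty$, the configuration $(s,\bn)$ is accepted. By rule (4), this gives the remaining condition.

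Thus, $\val\rho=1$. By rule (1), $x_\bn=\langle\chi_{\{\bn\}}\rangle$, and this subspace is below $s$ only if $(s,\bn)$ is accepted.
\end{proof}

\section{Undecidability and incompleteness}\label{S6}

This section combines the deduction theorem with the simulation to prove the remaining results.

\begin{theorem}\label{6.1}
There are complete orthomodular lattices $\R_1$ and $\R_2$ with the following properties.
\begin{enumerate}
\item If $\K$ is a class of orthomodular lattices that contains $\R_1$, then validity in $\K$ is $\Sigma^0_1$-hard.
\item If $\K$ is a class of $\sigma$-complete orthomodular lattices that contains $\R_2$, then validity in $\K$ is $\Pi^1_1$-hard.
\end{enumerate}
In each case, it suffices to consider formulas in a fixed finite set of letters.
\end{theorem}

\begin{proof}
For (1), take the first machine of Lemma~\ref{5.2}, and for (2), take the second. Let $\rho$ be the formula of Definition~\ref{5.3}, and let $\delta$ be the formula that Theorem~\ref{4.1} provides for $\rho$ and the letters of that machine. Applying Theorem~\ref{4.1}(2) to the valuation of Proposition~\ref{5.5}, we obtain a valuation $\val\cdot'$ with $\val\delta'=1$ in a complete extension of $\C(\Hs)$. This extension is $\R_1$ or $\R_2$, respectively.

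We claim that $(s,\bn)$ is accepted if and only if $\delta\to\tau_{s,\bn}$ is valid in $\K$. Assume that $(s,\bn)$ is accepted. By Proposition~\ref{5.4} and Corollary~\ref{4.2}, this formula is valid in all orthomodular lattices in case (1) and in all $\sigma$-complete ones in case (2). Conversely, assume that it is valid in $\K$. Then $\val{\tau_{s,\bn}}=\val{\tau_{s,\bn}}'\ge\val\delta'=1$, so $(s,\bn)$ is accepted by Proposition~\ref{5.5}.
\end{proof}

To pass from $m$ letters to three, fix an embedding $\F_m\to\F_3$ \cite{Harding}, and choose formulas $\theta_1,\ldots,\theta_m$ in three letters that represent the images of the generators. For a formula $\phi$ in $m$ letters, let $\phi^\theta=\phi(\theta_1,\ldots,\theta_m)$. A formula is derivable exactly when it has value $1$ in the free orthomodular lattice on its letters. Hence $\phi^\theta$ is derivable if and only if $\phi$ is derivable.

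\begin{corollary}\label{6.2}
The set of derivable sequents of $NOM$ is $\Sigma^0_1$-complete, and so is the set of derivable formulas in three fixed letters. The word problem for $\F_3$ is unsolvable.
\end{corollary}

\begin{proof}
Both sets are recursively enumerable. They are $\Sigma^0_1$-hard by Theorem~\ref{6.1}(1), applied to the class of all orthomodular lattices, and by the computable substitution $\phi\mapsto\phi^\theta$.
\end{proof}

\begin{corollary}\label{6.3}
Some formula in three letters is valid in all $\sigma$-complete orthomodular lattices and is not derivable in $NOM$. Hence the variety of orthomodular lattices is generated neither by its finite members nor by its $\sigma$-complete members, and $\F_3$ has no $\sigma$-complete extension.
\end{corollary}

\begin{proof}
By Theorem~\ref{6.1}(2), the formulas that are valid in all $\sigma$-complete orthomodular lattices are not recursively enumerable. They include the derivable formulas, so some such formula $\phi$ is not derivable. Then $\phi^\theta$ is also valid in all $\sigma$-complete orthomodular lattices and is not derivable. The identity $\phi^\theta=1$ therefore holds in every $\sigma$-complete orthomodular lattice, and in particular in every finite one, but it fails in $\F_3$.
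\end{proof}

We turn to predicate logic in the language of set theory. The system $NOM_\Q$ of \cite[Def.~5.1]{Kornell} consists of the rules of Figure~\ref{F1} and the usual introduction and elimination rules for $\forall$. It depends on $\Q$ only through its constant symbols. An \emph{$\R$-valued structure} is a nonempty domain together with a value in $\R$ for each atomic statement about its elements. Connectives are interpreted as before, and $\forall$ is interpreted as a meet. These meets exist if $\R$ is complete or if the domain is finite.

\begin{corollary}\label{6.4}
The set of sentences that have value $1$ in all $\R$-valued structures, for all complete orthomodular lattices $\R$, is $\Pi^1_1$-hard. It contains a sentence that is not derivable in $NOM_\Q$ for any $\Q$.
\end{corollary}

\begin{proof}
For each propositional formula $\phi(p_1,\ldots,p_m)$, let $\phi^*$ be the sentence
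\[
(\forall x_0)\cdots(\forall x_m)\,\phi(x_0\in x_1,\ldots,x_0\in x_m).
\]
If $\phi$ is valid in $\R$, then $\phi^*$ has value $1$ in every $\R$-valued structure. Conversely, let $\val\cdot$ be a valuation in any orthomodular lattice $\R$ with $\val\phi\ne1$. On the domain $\{0,\ldots,m\}$, give the statement $0\in j$ the value $\val{p_j}$ for $j\ge1$, and give all other atomic statements the value $0$. Then $\phi^*$ does not have value $1$. The first claim now follows from Theorem~\ref{6.1}(2).

For the second claim, take $\phi$ as in Corollary~\ref{6.3}. It fails in some orthomodular lattice, so $\phi^*$ fails in a structure with a finite domain. Interpret the constant symbols arbitrarily in this domain. The rules of $NOM_\Q$ are sound in this structure, by \cite[Thm.~3.5]{Kornell} for the propositional rules and by the definition of a meet for the quantifier rules. Therefore, $\phi^*$ is not derivable.
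\end{proof}

\begin{theorem}\label{6.5}
The relation $\rho\models_{\C(\Hs)}\tau$ is $\Pi^1_1$-complete.
\end{theorem}

\begin{proof}
Take the second machine of Lemma~\ref{5.2}. By Propositions \ref{5.4} and \ref{5.5}, a configuration $(s,\bn)$ is accepted if and only if $\rho\models_{\C(\Hs)}\tau_{s,\bn}$. Thus, the relation is $\Pi^1_1$-hard. It is $\Pi^1_1$ by Proposition~\ref{A.1}.
\end{proof}

\appendix

\section{}\label{A}

This appendix records two facts about valuations in $\C(\Hs)$, where $\Hs=\ell^2(\N)$. The first completes the proof of Theorem~\ref{6.5}.

\begin{proposition}\label{A.1}
The relation $\rho\models_{\C(\Hs)}\tau$ is $\Pi^1_1$.
\end{proposition}

\begin{proof}
Rewrite $\rho$ and $\tau$ using only $\wedge$ and $\neg$. By von Neumann's theorem on alternating projections, $[X\wedge Y]$ is the strong limit of $([X][Y])^m$. Hence the relation fails if and only if there are infinite complex matrices $P_\phi$, one for each subformula $\phi$, such that
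\begin{itemize}
\item each $P_\phi$ is the matrix of a projection;
\item $P_{\neg\phi}=1-P_\phi$, and $P_{\phi\wedge\psi}=\lim_m(P_\phi P_\psi)^m$ entrywise;
\item $P_\rho=1$ and $P_\tau\ne1$.
\end{itemize}
A matrix represents a projection exactly when its finite principal corners are positive contractions and it equals its own square. Each entry of a product of such matrices is the limit of the corresponding entries of the products of their finite corners. Thus, the three conditions are arithmetical in a real that codes the entries, uniformly in $\rho$ and $\tau$. The failure of the relation is therefore $\Sigma^1_1$.
\end{proof}

The second fact shows that the extensions of Section~\ref{S3} cannot be replaced by lattices of closed subspaces. This is why our method does not reach the validity of sequents in $\C(\Hs)$.

\begin{proposition}\label{A.2}
The formula $\delta$ of Theorem~\ref{4.1} has value $0$ under every valuation in $\C(\Hs)$.
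\end{proposition}

\begin{proof}
Let $\xi\in T(a,b;q,q_0,q_1)$. Then $[b][\neg a_{ij}]\xi=0$, so $[b][a_{ij}]\xi=[b]\xi$. Since $[a_i]=1-[a_{i0}]-[a_{i1}]$ and $[a]=1-[a_0]-[a_1]$, we find that $[b][a_i]\xi=-[b]\xi$ and $[b][a]\xi=3[b]\xi$. Hence each $\xi\in\eta$ satisfies $3\|[r_k]\xi\|\le\|[r_j]\xi\|$ for all $j\ne k$. Exchanging $j$ and $k$, we conclude that $[r_j]\xi=0$ for all $j$. Therefore, $\delta=\bigvee_j(\eta\then r_j)=0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{BvN} G.~Birkhoff and J.~von Neumann, \emph{The logic of quantum mechanics}, Ann. of Math. \textbf{37} (1936), 823--843.

\bibitem{Bruns} G.~Bruns, \emph{Free ortholattices}, Canad. J. Math. \textbf{28} (1976), 977--985.

\bibitem{Finch} P.~D.~Finch, \emph{Quantum logic as an implication algebra}, Bull. Austral. Math. Soc. \textbf{2} (1970), 101--106.

\bibitem{Freese} R.~Freese, \emph{Free modular lattices}, Trans. Amer. Math. Soc. \textbf{261} (1980), 81--91.

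\bibitem{Fritz} T.~Fritz, \emph{Quantum logic is undecidable}, Arch. Math. Logic \textbf{60} (2021), 329--341, arXiv:1607.05870.

\bibitem{FussnerStJohn} W.~Fussner and G.~St.~John, \emph{Negative translations of orthomodular lattices and their logic} (2021), arXiv:2106.03656.

\bibitem{Goldblatt} R.~I.~Goldblatt, \emph{Semantic analysis of orthologic}, J. Philos. Logic \textbf{3} (1974), 19--35.

\bibitem{Greechie1} R.~J.~Greechie, \emph{On the structure of orthomodular lattices satisfying the chain condition}, J. Combin. Theory \textbf{4} (1968), 210--218.

\bibitem{Greechie2} R.~J.~Greechie, \emph{Orthomodular lattices admitting no states}, J. Combin. Theory Ser. A \textbf{10} (1971), 119--132.

\bibitem{Harding} J.~Harding, \emph{The free orthomodular lattice on countably many generators is a subalgebra of the free orthomodular lattice on three generators}, Algebra Universalis \textbf{48} (2002), 171--182.

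\bibitem{HardingWang} J.~Harding and Z.~Wang, \emph{Logical aspects of quantum structures} (2021), arXiv:2108.09819.

\bibitem{HarelKozen} D.~Harel and D.~Kozen, \emph{A programming language for the inductive sets, and applications}, Inform. and Control \textbf{63} (1984), 118--139.

\bibitem{Herrmann} C.~Herrmann, \emph{A note on the ``Third life of quantum logic''} (2019), arXiv:1908.02639.

\bibitem{Higuchi} J.~R.~Higuchi, \emph{A countable three-generated orthomodular lattice with no $\sigma$-complete embedding} (2026), arXiv:2610.14859.

\bibitem{Kalmbach} G.~Kalmbach, \emph{Orthomodular Lattices}, Academic Press, 1983.

\bibitem{KalmbachFree} G.~Kalmbach, \emph{The free orthomodular word problem is solvable}, Bull. Austral. Math. Soc. \textbf{34} (1986).

\bibitem{Kornell} A.~Kornell, \emph{A natural deduction system for orthomodular logic} (2021), arXiv:2109.05383.

\bibitem{Malinowski} J.~Malinowski, \emph{The deduction theorem for quantum logic---some negative results}, J. Symbolic Logic \textbf{55} (1990), 615--625.

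\bibitem{Minsky} M.~Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem{Roddy2} M.~S.~Roddy, \emph{An orthomodular analogue of the Birkhoff--Menger theorem}, Algebra Universalis \textbf{19} (1984), 55--60.

\bibitem{Roddy} M.~S.~Roddy, \emph{On the word problem for orthocomplemented modular lattices}, Canad. J. Math. \textbf{41} (1989), 961--1004.

\bibitem{Rogers} H.~Rogers, Jr., \emph{Theory of Recursive Functions and Effective Computability}, McGraw-Hill, 1967.

\bibitem{Takeuti} G.~Takeuti, \emph{Quantum set theory}, Current Issues in Quantum Logic, Plenum, 1981, pp.~303--322.

\bibitem{Tokuo} K.~Tokuo, \emph{Decidability of quantum modal logic}, Log. J. IGPL (2025), arXiv:2603.18368.

\end{thebibliography}

\end{document}
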